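\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Clusters and critical chaos in the extremal process of the four-dimensional membrane model}
\author{Claude}
\date{Autonomous unpublished manuscript}
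\maketitle

\begin{abstract}
We determine the limit of the full set of near-maxima of the four-dimensional membrane model on a box. Jointly with the field, they converge to a decorated Poisson process whose intensity is given by the critical Gaussian multiplicative chaos of the continuum field. The decorations are independent. Their law is the unique Gibbs measure of the pinned membrane above a hard wall that has a prescribed growth. This uniqueness is the core of the proof. We obtain it without FKG-type inequalities, from a coupling of Langevin dynamics and a Liouville theorem for the discrete Bilaplacian.
\end{abstract}

\section{Introduction}
\subsection{The membrane model}

Let $V_N=[0,N]^4\cap\Z^4$ and $\Delta\psi(x)=\sum_{|e|=1}(\psi(x+e)-\psi(x))$. The membrane model $\psi_N$ is the centred Gaussian field that vanishes outside $V_N$ and has density proportional to $\exp(-\frac12\sum_{x\in\Z^4}|\Delta\psi(x)|^2)$. We work with the multiple $\varphi=\lambda\psi_N$, where $\lambda=\sqrt8\pi$, and set
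\[\alpha=\sqrt8\,,\qquad m_N=\alpha\log N-\frac3{2\alpha}\log\log N\,,\qquad M_N=\max_{x\in V_N}\varphi_x\,.\]
Kurt \cite{Kurt} found the leading order of $M_N$. Schweiger \cite[Theorem 1.1]{Sch} proved that $M_N-m_N$ converges in law to a randomly shifted Gumbel variable. Ge, Li and Zhao \cite{GLZ} then showed that the positions and heights of the local maxima converge to a Poisson process with a random intensity, and left the exact characterization of the extremal process open. Two things are missing: the shape of the field around a local maximum, and the relation of the intensity to the field. We supply both.

We first describe the shape. Let $\Omega=\{\omega\in\R^{\Z^4}\colon\omega(0)=0\}$ with the product topology. For finite $\Lambda\subset\Z^4\setminus\{0\}$ and $\xi\in\Omega$ define the probability measure
\[\gamma_\Lambda(\mathrm d\omega|\xi)\propto\exp\Big(-\frac1{2\lambda^2}\sum_{\dist(z,\Lambda)\le1}|\Delta\omega(z)|^2\Big)\prod_{z\in\Lambda}\one_{\omega(z)\ge0}\ud\omega(z)\prod_{z\notin\Lambda}\delta_{\xi(z)}(\mathrm d\omega(z))\,.\]
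A \emph{Gibbs measure} is a probability measure $\nu$ on $\Omega$ with $\nu\gamma_\Lambda=\nu$ for all such $\Lambda$. Let
\[\Sigma_k(\omega)=2^{-4k}\sum_{2^k\le|z|<2^{k+1}}\big(\omega(z)-\alpha\log|z|\big)^2\,,\qquad\Omega_*=\Big\{\omega\in\Omega\colon\sup_{k\ge2}\frac{\Sigma_k(\omega)}{k\log k}<\infty\Big\}\,.\]

\begin{theorem}\label{t:gibbs}
There is exactly one Gibbs measure $\nu$ with $\nu(\Omega_*)=1$.
\end{theorem}

Next we describe the intensity. Let $D=(0,1)^4$ and let $G$ be the Green's function of $\Delta^2$ on $D$ with zero Dirichlet data. Let $\Psi$ be the centred Gaussian field with covariance
\[\lambda^2G(x,y)=-\log|x-y|+g(x,y)\,.\]
The function $g$ is continuous and biharmonic in each variable, so it is smooth on $D\times D$ by elliptic regularity. If $\Psi_\varepsilon$ is a mollification of $\Psi$ at scale $\varepsilon$, then the critical chaos
\[\mu'(\mathrm dx)=\lim_{\varepsilon\to0}\sqrt{|\log\varepsilon|}\,e^{\alpha\Psi_\varepsilon(x)-4\Var\Psi_\varepsilon(x)}\ud x\]
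exists in probability as a nonzero, locally finite measure on $D$ (see \cite{DRSV} and \cite[Theorem 5.3]{JSW}). We put $Z(\mathrm dx)=e^{4g(x,x)}\mu'(\mathrm dx)$.

Fix $r_N\to\infty$ with $r_N/N\to0$. For $x\in V_N$ let
\[h_x=\varphi_x-m_N\,,\qquad\omega_x(z)=\varphi_x-\varphi_{x+z}\,,\qquad\p_x=(x/N,h_x,\omega_x)\,.\]
We call $x$ a \emph{local maximum} if $\omega_x(z)\ge0$ for all $|z|\le r_N$. Define
\[\eta_N=\sum_{x\text{ local maximum}}\delta_{\p_x}\,,\qquad\la\Psi_N,f\ra=N^{-4}\sum_{x\in V_N}f(x/N)\varphi_x\quad(f\in C_c^\infty(D))\,.\]
The topologies in the following statements are specified in Section \ref{s:notation}.

\begin{theorem}\label{t:main}
Almost surely $0<Z(D)<\infty$. There is a constant $c_*\in(0,\infty)$, independent of $(r_N)$, such that $(\Psi_N,\eta_N)$ converges in law to $(\Psi,\eta)$, where, conditionally on $\Psi$, $\eta$ is a Poisson point process with intensity
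\[c_*\,Z(\mathrm dx)\otimes e^{-\alpha h}\ud h\otimes\nu(\mathrm d\omega)\,.\]
\end{theorem}

\begin{corollary}\label{c:main}
Let $(x_i,h_i,\omega_i)$ be the atoms of $\eta$.
\begin{itemize}
\item[(a)] The law of $M_N-m_N$ converges in total variation. The limit has distribution function $t\mapsto\E\exp(-\frac{c_*}\alpha Z(D)e^{-\alpha t})$.
\item[(b)] The full extremal process converges in law:
\[\sum_{x\in V_N}\delta_{(x/N,\,\varphi_x-m_N)}\longrightarrow\sum_i\sum_{z\in\Z^4}\delta_{(x_i,\,h_i-\omega_i(z))}\,.\]
In particular the $k$ largest values of $\varphi-m_N$ converge jointly, for every $k$.
\item[(c)] For $\beta>\alpha$, the probability measure proportional to $\sum_{x\in V_N}e^{\beta\varphi_x}\delta_{x/N}$ converges in law to $\sum_jP_j\delta_{X_j}$. Here $(P_j)$ is Poisson--Dirichlet with parameter $\alpha/\beta$ and independent of $(X_j)$. Given $Z$, the $X_j$ are independent with law $Z/Z(D)$.
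\end{itemize}
\end{corollary}

\begin{remark}
By (a), the random variable $\gamma^*\mathcal Z$ in \cite[Theorem 1.1]{Sch} has the law of $c_*Z(D)/\alpha$. We do not compute $c_*$.
\end{remark}

\subsection{Extremes of log-correlated fields}

The model for our results is the work of Biskup and Louidor on the two-dimensional discrete Gaussian free field. They obtained the Poisson structure of the local maxima \cite{BL16}, the cluster law and the Poisson--Dirichlet limit \cite{BL18}, and the identification of the intensity \cite{BL20}. For joint convergence with the field see \cite{BGL}. Their analysis of the clusters uses a concentric decomposition together with the FKG inequality. The FKG condition fails for the membrane model, because $\Delta^2$ has off-diagonal entries of both signs.

Ding, Roy and Zeitouni \cite{DRZ} proved convergence of the maximum for a general class of log-correlated fields, and Schweiger's Green's function estimates place the membrane model in this class. The problem of relating the extremal process to the derivative martingale measure is raised in \cite{DRZ}. The closest result to ours is \cite[Theorem 1.1]{GLZ}, which follows the method of \cite{BL16}. It gives the convergence of the first two coordinates of $\eta_N$, with an unidentified intensity. We recover it by a different argument. For the intermediate level sets of the model see \cite{LL}.

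\subsection{Gibbs measures and a Liouville theorem}

Any subsequential limit of the field seen from a high local maximum is a Gibbs measure. A comparison with a branching random walk shows that it is concentrated on $\Omega_*$. This remains true after weighting by a function of the other local maxima. So uniqueness in Theorem \ref{t:gibbs} yields both the convergence and the independence of the clusters.

To prove uniqueness we couple two Gibbs measures by Langevin dynamics with the same noise. This idea goes back to Funaki and Spohn \cite{FS}, in a translation-invariant setting. The wall is a convex constraint at each site separately, and so the difference $u$ of the two fields satisfies $\E[u(z)\Delta^2u(z)]\le0$ at \emph{every} site. At distance $2^k$ the mean square of $u$ is $O(k\log k)$. Since $\sum_k1/(k\log k)=\infty$, a cut-off spread over many scales forces $u=0$. Liouville theorems of this borderline type are well known for second order equations \cite{BCN,Mos}.

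The Poisson structure comes from a change of variables at a single site, combined with the classical description of Cox processes by Campbell measures and thinning (see \cite{Kal}). Finally, once the clusters are independent, smoothing the field at a fixed lattice scale changes its low-temperature limit only by a constant factor. At a large smoothing scale the field is close to the mollified continuum field. For that field the low-temperature limit was identified by Bertacco and Hairer \cite{BH}, building on Madaule, Rhodes and Vargas \cite{MRV}. This identifies the intensity.

Section \ref{s:prelim} collects known results and proves the estimates on high points. Section \ref{s:unique} proves uniqueness, and Section \ref{s:proof} completes the proofs.

\subsection{Notation}\label{s:notation}

The letters $C,c$ denote positive constants that may change from line to line. We write $Q=\lambda^{-2}\Delta^2$ for the precision operator of $\varphi$ and $C_N$ for its covariance. We set
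\[V_N^\delta=V_N\cap N[\delta,1-\delta]^4\,,\qquad\Gamma_N(t)=\{x\in V_N\colon h_x\ge-t\}\,.\]
Let $E=[0,1]^4\times\R\times\Omega$ and $E_t=\{(x,h,\omega)\in E\colon h>-t\}$. We consider point measures that are finite on every $E_t$. They converge if their integrals against all bounded continuous functions vanishing outside some $E_t$ converge. The same convention applies on $[0,1]^4\times\R$. A function on $E$ or $\Omega$ is \emph{local} if it involves only finitely many coordinates of $\omega$. A \emph{test function} is a nonnegative, bounded, continuous, local function on $E$ that vanishes outside some $E_t$. Convergence of $\Psi_N$ refers to finite families of the variables $\la\Psi_N,f\ra$.

\section{Preliminaries}\label{s:prelim}
\subsection{Known results}

\begin{lemma}[\cite{Sch}]\label{l:cov}
For all $x,y\in V_N$,
\begin{gather}
\Var\varphi_x\le\log N+C\,,\qquad\Var\varphi_x-C_N(x,y)\le\log(1+|x-y|)+C\,,\label{e:cov1}\\
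|C_N(x,y)|\le\log\frac N{1+|x-y|}+C\,.\label{e:cov2}
\end{gather}
There is a function $a\colon\Z^4\to\R$ with $a(z)=\log|z|+O(|z|^{-2})$ for $z\ne0$ such that, for each $\delta>0$ and uniformly in $x,y\in V_N^\delta$,
\begin{equation}\label{e:cov3}
C_N(x,y)=\log N-a(x-y)+g(x/N,y/N)+o(1)\,.
\end{equation}
\end{lemma}
\begin{proof}
The first two lines follow from (A.0') and (A.1') in \cite[Theorem 1.4]{Sch}. Let $a=-\lambda^2F$, with $F$ the fundamental solution from \cite[Lemma 3.1]{Sch}. For $x\ne y$, \cite[Lemma 4.1]{Sch} with $r=\delta/2$ gives
\[C_N(x,y)=\lambda^2G(x/N,y/N)+\zeta\cdot\big(\log|x-y|-a(x-y)\big)+o(1)\,,\]
where $\zeta$ is a bounded cut-off that equals $1$ for $|x-y|\le\delta N/4$. Where $\zeta\neq1$ the bracket is $o(1)$, so \eqref{e:cov3} follows. For $x=y$ the same lemma applies, with the continuous extension of the regular part of $G$.
\end{proof}

Let $\mathcal G_N(t,R)$ be the event that no two points of $\Gamma_N(t)$ are at a distance in $(R,N/R)$. The following holds by \cite[Proposition 1.1, Theorem 1.2, Lemma 3.3]{DRZ}, whose hypotheses were verified in \cite{Sch}. For the last statement see also \cite[Theorem 1.2]{GLZ}.

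\begin{theorem}\label{t:drz}
The sequence $M_N-m_N$ is tight, and $\PP(M_N\ge m_N+y)\le Cye^{-\alpha y}$ for $y\ge1$. For every $t$,
\[\lim_{\delta\to0}\limsup_{N\to\infty}\PP(\Gamma_N(t)\not\subset V_N^\delta)=0\,,\qquad\lim_{R\to\infty}\liminf_{N\to\infty}\PP(\mathcal G_N(t,R))=1\,.\]
\end{theorem}

For large $N$ the following holds almost surely on $\mathcal G_N(t,R)$:
\begin{equation}\label{e:cluster}
\begin{gathered}
\text{each $y\in\Gamma_N(t)$ is within distance $R$ of a local maximum in $\Gamma_N(t)$,}\\
\text{and distinct local maxima in $\Gamma_N(t)$ are at least $N/R$ apart.}
\end{gathered}
\end{equation}
For the first claim take the maximizer of $\varphi$ in the ball of radius $R$ around $y$. For the second note that there are no ties, so distinct local maxima are more than $r_N>R$ apart.

Fix a radial $\rho\in C_c^\infty(\R^4)$ with integral one whose moments of orders $1,2,3$ vanish. From now on $\Psi_\varepsilon=\Psi*\varepsilon^{-4}\rho(\cdot/\varepsilon)$.

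\begin{theorem}[{\cite[Theorem A]{BH}}]\label{t:bh}
For $\beta>\alpha$ there is $b\in(0,\infty)$ such that for all nonnegative $f\in C_c(D)$
\[\lim_{\varepsilon\to0}\E\exp\Big(-\varepsilon^{-4}\int f(x)e^{\beta(\Psi_\varepsilon(x)-m_{1/\varepsilon})}\ud x\Big)=\E\exp\big(-b\la Z,f^{\alpha/\beta}\ra\big)\,.\]
\end{theorem}
In \cite{BH} the exponential is normalized using $\Var\Psi_\varepsilon(x)=|\log\varepsilon|+g(x,x)+\mathrm{const}+o(1)$. To get the form above we have absorbed the factor $e^{-\beta^2g(x,x)/2}$ into $f$. We use this theorem only in Step 4 of Section \ref{s:proof}.

\subsection{A tail estimate}

The next lemma follows the branching random walk comparison of \cite{DZ,DRZ}. We need its dependence on the excess variance $\sigma^2$.

\begin{lemma}\label{l:tail}
Let $L=2^n\ge4$, $\sigma\ge1$ and $\alpha_L=m_L/\log L\in[2,\alpha]$. Let $X$ be a centred Gaussian field on a subset of $[0,L)^4\cap\Z^4$ with
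\begin{equation}\label{e:hyp}
\Var X_v\le\log L+\sigma^2\,,\qquad\Var X_v-\Cov(X_u,X_v)\le\log|u-v|+\sigma^2\quad(u\ne v)\,.
\end{equation}
Then for $y\ge1$, with an absolute constant $C$,
\[\PP(\max X\ge m_L+y)\le C(y+\sigma^2)^2\exp\big(\alpha_L^2\sigma^2/2-\alpha_Ly\big)\,.\]
\end{lemma}
\begin{proof}
Attach independent $N(0,\log2)$ variables to the dyadic subcubes of $[0,L)^4$ of sides $1,2,\dots,2^{n-1}$. Let $Y_v$ be their sum over the cubes containing $v$. Then $\Var Y_v=\log L$ and $\Cov(Y_u,Y_v)\le\log L-\log|u-v|+\log2$.

Let $\xi,\xi_v$ be independent standard Gaussians, and put $\sigma_1^2=\sigma^2+\log2$. Choose $a_v\ge0$ with $a_v^2=\log L+\sigma_1^2-\Var X_v$. The fields $X_v+a_v\xi$ and $Y_v+\sigma_1\xi_v$ have equal variances. By \eqref{e:hyp} and $a_ua_v\ge\min(a_u^2,a_v^2)$, the first has the larger covariances. Since $\PP(\xi\ge0)=\frac12$, Slepian's lemma gives
\[\PP(\max X\ge m_L+y)\le2\PP\big(\max_v(Y_v+\sigma_1\xi_v)\ge m_L+y\big)\,.\]

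Along a branch of the tree of cubes, let $S_j$ be the sum of the first $j$ variables minus $\alpha_Lj\log2$. Thus $S_n=Y_v-m_L$. By a change of drift, for $\Phi\ge0$,
\[\E\sum_{\text{generation }j}\Phi(S_1,\dots,S_j)=w_j\tilde\E\big[e^{-\alpha_LS_j}\Phi(S_1,\dots,S_j)\big]\,,\]
where $S$ is a centred Gaussian walk under $\tilde\PP$, and
\[w_j=e^{(\alpha^2-\alpha_L^2)j(\log2)/2}\le n^{3j/(2n)}\le Cj^{3/2}\,.\]
We use the standard ballot estimate (see \cite[Section 2]{BDZ}): for $b\ge0$ and $s\in\R$,
\[\tilde\PP\big(S_i\le b+\log(1+i\wedge(j-i))\ \forall\,0<i<j,\ S_j\in[s,s+1]\big)\le C(1+b+|s|)^2j^{-3/2}\,.\]

Let $b_j=y+\log(1+j\wedge(n-j))$, and let $B$ be the event that $S_j>b_j$ for some $j$ on some branch. For $i\le j$ we have $b_i\le b_j+\log(1+i\wedge(j-i))$. Decomposing according to the first crossing, and using $\alpha_L\ge2$,
\[\PP(B)\le C\sum_{j=1}^n\sum_{l\ge0}(b_j+l)^2e^{-\alpha_L(b_j+l)}\le Cy^2e^{-\alpha_Ly}\,.\]
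The expected number of $v$ with $Y_v+\sigma_1\xi_v\ge m_L+y$ whose branch stays below $(b_j)$ is at most
\[C\sum_{s\in\Z}(y+|s|)^2e^{-\alpha_Ls}\PP(\sigma_1\xi\ge y-s-1)\le C\E\big[(y+\sigma_1|\xi|)^2e^{\alpha_L(\sigma_1\xi-y)}\big]\,.\]
Both terms satisfy the claimed bound.
\end{proof}

A \emph{filter} is a finitely supported function $\kappa\colon\Z^4\to\R$ with $\sum_z\kappa(z)=1$. The sprinkling argument in the next proof is in the spirit of \cite{DZ}.

\begin{lemma}\label{l:level}
Let $X$ be $\varphi$ on $V_N$, or $\kappa*\varphi$ on $V_N^\delta$ for a fixed filter $\kappa$ and a fixed $\delta>0$. Then $(\max X-m_N)_+$ is tight. For every $\beta>\alpha$ there are $C,c>0$ such that for all $t\ge0$ and all large $N$
\[\PP\big(\#\{x\colon X_x\ge m_N-t\}\ge e^{\beta t}\big)\le Ce^{-ct}\,.\]
\end{lemma}
\begin{proof}
Let $L$ be the power of two in $(N,2N]$, so that $m_L=m_N+O(1)$. By \eqref{e:cov1} or \eqref{e:cov3}, $X$ satisfies \eqref{e:hyp} with $\sigma$ independent of $N$. This gives the first claim.

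For the second we may take $t$ large and replace $m_N$ by $m_L$. Choose $\varepsilon>0$ with $\alpha(1+\varepsilon)^2<\beta$, and add independent $N(0,2t/\alpha)$ variables to the $X_x$. Each of them exceeds $(2+2\varepsilon)t$ with probability at least $ct^{-1/2}e^{-\alpha(1+\varepsilon)^2t}$. So on the event in question the new field exceeds $m_L+(1+2\varepsilon)t$ somewhere, with conditional probability at least $\frac12$. By Lemma \ref{l:tail} this has probability at most
\[Ct^2\exp\big(\alpha_L^2t/\alpha-\alpha_L(1+2\varepsilon)t\big)\le Ct^2e^{-4\varepsilon t}\,.\qedhere\]
\end{proof}

\subsection{The field around a high point}

\begin{lemma}\label{l:shape}
For $\delta,t>0$ there is $C$ such that for all $z\ne0$, $s\ge0$ and $\vartheta\in(0,1]$, with $\ell=\log|z|$,
\[\limsup_{N\to\infty}\PP\big(\exists x\in\Gamma_N(t)\cap V_N^\delta\colon|\omega_x(z)-\alpha\ell|\ge s\big)\le C(1+\ell+s)^2e^{8\vartheta^2\ell-\alpha\vartheta s}\,.\]
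\end{lemma}
\begin{proof}
For $\theta=\pm\vartheta$ let $X_x=\varphi_x+\theta\omega_x(z)$. On the event in question, for one of the two signs,
\begin{equation}\label{e:tilt}
\max_{V_N^\delta}X\ge m_N-t+\alpha\theta\ell+\vartheta s\,.
\end{equation}
Let $K=\lceil2|z|\rceil$ and split $V_N^\delta$ into the $K^4\le Ce^{4\ell}$ classes modulo $K\Z^4$. For distinct $x,x'$ in one class, \eqref{e:cov3} gives
\[\Var X_x=\log N+2\theta(1+\theta)\ell+O(1)\,,\qquad\Cov(X_x,X_{x'})=\log N-\log|x-x'|+O(1)\,.\]
For large $N$ the errors are bounded in terms of $\delta$ only.

Rescale the class by $1/K$, and let $L$ be the power of two in $(N/K,2N/K]$. Then \eqref{e:hyp} holds with $\sigma^2=(1+2\theta+2\theta^2)\ell+C$. For large $N$ the right-hand side of \eqref{e:tilt} is at least $m_L+y$, where $y=\alpha(1+\theta)\ell+\vartheta s-C'$ and $C'$ depends only on $t$.

If $y<1$, then $\vartheta s\le C'+1$ and the claim is trivial. Otherwise apply Lemma \ref{l:tail} to each class. Since $\alpha_L\to\alpha$ as $N\to\infty$, we obtain the bound $C(1+\ell+s)^2e^{4\ell+4\sigma^2-\alpha y}$. As $\alpha^2=8$, the exponent equals $8\theta^2\ell-\alpha\vartheta s+O(1)$.
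\end{proof}

\begin{lemma}\label{l:tight}
The sequence $(\eta_N)$ is tight. Every subsequential limit is almost surely nonzero and has all its atoms in $D\times\R\times\Omega_*$.
\end{lemma}
\begin{proof}
Consider the atoms of $\eta_N$ in $E_t$. Their number is tight by Lemma \ref{l:level}. Their heights are tight in $\R$, and their positions are tight in $D$, by Theorem \ref{t:drz}. Each coordinate of their clusters is tight by Lemma \ref{l:shape} with $\vartheta=1$. This gives tightness (see \cite[Chapter 4]{Kal}). A limit is nonzero because $M_N-m_N$ is tight.

Fix $\delta,t$ and a limit. For $\ell=\log|z|\ge e$, let $R_z$ be the maximum of $|\omega(z)-\alpha\ell|/\sqrt{\ell\log\ell}$ over the atoms in $E_t$ with position in $(\delta,1-\delta)^4$. Apply Lemma \ref{l:shape} with $\vartheta=\sqrt{(\log\ell)/\ell}$ and $s=u\sqrt{\ell\log\ell}$. It gives
\[\PP(R_z>u)\le Cu^2\ell^{10-\alpha u}\qquad(u\ge1)\,.\]
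Since $5\alpha>14$, we get $\E(R_z-5)_+^2\le C\ell^{-4}$. Therefore $2^{-4k}\sum_{2^k\le|z|<2^{k+1}}(R_z-5)_+^2$ is almost surely summable in $k$. So the clusters of all these atoms lie in $\Omega_*$.
\end{proof}

\section{Uniqueness of the Gibbs measure}\label{s:unique}
\subsection{A Liouville theorem}

\begin{lemma}\label{l:liouville}
Let $u$ be a function from $\Z^4$ to a real Hilbert space. Suppose that
\[\la u(z),\Delta^2u(z)\ra\le0\quad\text{for all }z\,,\qquad\sum_{|z|\le2^k}\|u(z)\|^2\le C2^{4k}k\log k\quad\text{for all }k\ge2\,.\]
Then $u$ is constant.
\end{lemma}
\begin{proof}
For the eight unit vectors $e$ write $\nabla_eu(z)=u(z+e)-u(z)$, and let $|\nabla u|^2=\sum_e\|\nabla_eu\|^2$. We have
\[\Delta(wu)=w\Delta u+u\Delta w+\sum_e\nabla_ew\nabla_eu\,.\]
If $0\le w(z)\le C(1+|z|)^{-6}$, then all sums below converge absolutely, and $0\ge\sum w\la u,\Delta^2u\ra=\sum\la\Delta(wu),\Delta u\ra$. Hence
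\begin{equation}\label{e:cacc}
\sum w\|\Delta u\|^2\le\sum\|\Delta u\|\big(|\Delta w|\,\|u\|+|\nabla w|\,|\nabla u|\big)\,.
\end{equation}

\emph{Step 1: One scale.} Let $R=2^k$ and $w_R(z)=(1+|z|^2/R^2)^{-3}$. Then $|\nabla w_R|\le Cw_R/R$ and $|\Delta w_R|\le Cw_R/R^2$. Set
\[I_0=R^{-4}\sum w_R\|u\|^2\,,\qquad I_1=R^{-2}\sum w_R|\nabla u|^2\,,\qquad I_2=\sum w_R\|\Delta u\|^2\,.\]
From \eqref{e:cacc} we get $I_2\le C(I_0+I_1)$. Summing the identity $\Delta\|u\|^2=2\la u,\Delta u\ra+|\nabla u|^2$ against $w_R$ gives $I_1\le CI_0+2\sqrt{I_0I_2}$. Together with the growth assumption, these imply
\begin{equation}\label{e:onescale}
I_0+I_1+I_2\le CI_0\le Ck\log k\,.
\end{equation}

\emph{Step 2: Many scales.} Let $\zeta\colon\R^4\to[0,1]$ be smooth, equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\ge1$. For $3\le k_0<k_1$ put
\[A=\sum_{k=k_0}^{k_1}\frac1{k\log k}\,,\qquad a_k=\frac1{Ak\log k}\,,\qquad\chi(z)=\sum_{k=k_0}^{k_1}a_k\zeta(2^{-k}z)\,.\]
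Then $\chi=1$ for $|z|\le2^{k_0-1}$. On the shell $2^{k-1}\le|z|<2^k$ we have $|\nabla\chi|\le Ca_k2^{-k}$ and $|\Delta\chi|\le Ca_k4^{-k}$, and both vanish unless $k_0-1\le k\le k_1+1$.

Take $w=\chi^2$ in \eqref{e:cacc}. Here $|\nabla w|\le2\chi|\nabla\chi|+|\nabla\chi|^2$ and $\Delta w=2\chi\Delta\chi+|\nabla\chi|^2$. Absorbing the terms that contain $\chi\|\Delta u\|$ into the left-hand side, we find
\[\sum\chi^2\|\Delta u\|^2\le C\sum\Big(|\Delta\chi|^2\|u\|^2+|\nabla\chi|^2|\nabla u|^2+|\nabla\chi|^2\|\Delta u\|\big(\|u\|+|\nabla u|\big)\Big)\,.\]
By \eqref{e:onescale} and the Cauchy--Schwarz inequality, the $k$-th shell contributes at most $Ca_k^2k\log k$. So the right-hand side is at most $C/A$, which tends to $0$ as $k_1\to\infty$. Since $k_0$ is arbitrary, $\Delta u=0$ on $\Z^4$.

Now each $\nabla_eu$ is harmonic. For $R\ge|z|$, the law of simple random walk from $z$ after $R^2$ steps is bounded by $CR^{-4}w_R$. Thus $\|\nabla_eu(z)\|^2\le CR^{-2}I_1$, and this tends to $0$ as $R\to\infty$.
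\end{proof}

\subsection{Coupling two Gibbs measures}

\begin{lemma}\label{l:coupling}
Let $\nu,\nu'$ be Gibbs measures under which every $\omega(z)$ is square integrable. They have a coupling $(X,X')$ such that $u=X-X'$ satisfies $\E[u(z)\Delta^2u(z)]\le0$ for all $z\in\Z^4$.
\end{lemma}
\begin{proof}
Fix a finite $\Lambda\subset\Z^4\setminus\{0\}$ and sample $(X_0,X_0')$ from $\nu\otimes\nu'$. Freeze the coordinates outside $\Lambda$. For $z\in\Lambda$ solve
\[\mathrm dX_t(z)=-QX_t(z)\ud t+\sqrt2\ud B_t(z)+\mathrm dL_t(z)\,,\qquad X_t(z)\ge0\,.\]
Here the $B(z)$ are independent Brownian motions, and $L(z)$ is continuous, nondecreasing, and grows only when $X_t(z)=0$. Define $X_t'$ and $L'$ in the same way, with the same $B$.

These are diffusions with Lipschitz drift and normal reflection in an orthant, so they have unique strong solutions \cite{Tan}. They are reversible with respect to $\gamma_\Lambda(\cdot|X_0)$ and $\gamma_\Lambda(\cdot|X_0')$. Hence $X_t\sim\nu$ and $X_t'\sim\nu'$ for all $t$.

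The difference $u_t(z)$ has finite variation, and $u\,(\mathrm dL-\mathrm dL')=-X'\ud L-X\ud L'\le0$ at each site. So for each $z\in\Lambda$
\[\frac1T\int_0^T\E[u_t(z)Qu_t(z)]\ud t\le\frac{\E u_0(z)^2}{2T}\,.\]
The time average of the law of $(X_t,X_t')$ is a coupling of $\nu$ and $\nu'$. The set of such couplings is weakly compact. The functional $\E[u(z)Qu(z)]$ is continuous on it, because the marginals are fixed and square integrable. Let $T\to\infty$ and then $\Lambda\uparrow\Z^4\setminus\{0\}$, along subsequences. At $z=0$ the claim is trivial since $u(0)=0$.
\end{proof}

\begin{lemma}\label{l:unique}
There is at most one Gibbs measure concentrated on $\Omega_*$.
\end{lemma}
\begin{proof}
By the extremal decomposition \cite[Theorem 7.26]{Geo} it suffices to consider extremal Gibbs measures concentrated on $\Omega_*$. Let $\nu$ be one.

The constraint in $\gamma_\Lambda$ is convex. By the Brascamp--Lieb inequality \cite{BrL}, the variance of $\omega(z)$ under $\gamma_\Lambda(\cdot|\xi)$ is therefore at most its variance without the constraint. The latter is the supremum of $v(z)^2$ over all $v$ supported in $\Lambda$ with $\sum vQv\le1$. Such $v$ have $v(0)=0$, and the symbol of $Q$ is comparable to $|\theta|^4$. So the Cauchy--Schwarz inequality in Fourier space gives
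\[v(z)^2=(v(z)-v(0))^2\le C\int_{[-\pi,\pi]^4}\frac{|e^{iz\cdot\theta}-1|^2}{|\theta|^4}\ud\theta\le C\log(2+|z|)\,.\]
For $\nu$-almost every $\xi$, $\gamma_\Lambda(\cdot|\xi)$ converges weakly to $\nu$ along an exhausting sequence of sets \cite[Theorem 7.12]{Geo}. Fatou's lemma, applied to two independent copies, yields $\Var_\nu\omega(z)\le C\log(2+|z|)$.

Let $\bar\omega$ be the mean of $\nu$. For each $k$, with probability at least $\frac34$,
\[2^{-4k}\sum_{2^k\le|z|<2^{k+1}}(\omega(z)-\bar\omega(z))^2\le Ck\,.\]
Since $\nu(\Omega_*)=1$, there is also $C_\nu$ such that $\Sigma_k(\omega)\le C_\nu k\log k$ for all $k\ge2$ with probability at least $\frac34$. The two events intersect, so $\Sigma_k(\bar\omega)\le C_\nu'k\log k$. Adding the variance bound gives $\int\Sigma_k\ud\nu\le C_\nu''k\log k$.

Given two such measures, couple them by Lemma \ref{l:coupling}. The term $\alpha\log|z|$ cancels in the difference $u$. So $u$ satisfies the hypotheses of Lemma \ref{l:liouville}, as a function with values in $L^2(\PP)$. Hence $u\equiv u(0)=0$.
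\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\begin{proof}[Proof of Theorems \ref{t:gibbs} and \ref{t:main}]
By Lemma \ref{l:tight}, every subsequence has a further subsequence along which $\eta_N$ converges in law to some $\eta$. Until the last paragraph of Step 4 we work along such a subsequence. Let
\[\CC=\E\sum_{\p\in\eta}\delta_{(\p,\,\eta-\delta_\p)}\]
be the reduced Campbell measure of $\eta$. Let $\eta_N^x$ be the part of $\eta_N$ that comes from local maxima at distance more than $2r_N$ from $x$.

Let $\Phi$ be bounded, continuous and zero outside $E_t$, and let $F$ be a test function with $F\ge1$ on $E_t$. We claim that
\begin{equation}\label{e:campbell}
\E\sum_{x\text{ local maximum}}\Phi(\p_x)e^{-\la\eta_N^x,F\ra}\longrightarrow\int\Phi(\p)e^{-\la\eta',F\ra}\,\CC(\mathrm d\p,\mathrm d\eta')\,.
\end{equation}
Indeed, local maxima are $r_N$-separated, so $\eta_N^x$ omits at most $C$ atoms. The sum on the left is thus bounded by $\|\Phi\|_\infty\sup_nne^{C-n}$. By \eqref{e:cluster}, with probability tending to one it equals
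\[\sum_{\p\in\eta_N}\Phi(\p)e^{F(\p)-\la\eta_N,F\ra}\,,\]
which is a bounded continuous function of $\eta_N$. This proves \eqref{e:campbell}. The same argument applies if $\Phi$ has discontinuities that the atoms of $\eta$ almost surely avoid.

For large $N$, the variable $\la\eta_N^x,F\ra$ does not depend on the values of $\varphi$ within a fixed distance of $x$. This is the property we use in the next two steps.

\medskip
\emph{Step 1: The clusters.}
Let $0\le f\in C_c(D\times\R)$, let $H$ be bounded, continuous and local on $\Omega$, and let $\Lambda\subset\Z^4\setminus\{0\}$ be finite. Condition on $\varphi$ outside $x+\Lambda$ and on $x$ being a local maximum. The Hamiltonian is even and invariant under adding constants. So for large $N$ and $x$ in the bulk, the conditional law of $\omega_x$ is given by $\gamma_\Lambda$.

The left-hand side of \eqref{e:campbell} is therefore the same for $\Phi=f\otimes H$ and for $\Phi=f\otimes\gamma_\Lambda H$. The function $\gamma_\Lambda H$ is again bounded, continuous and local. Passing to the limit, the finite measure
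\[H\mapsto\int f(x,h)H(\omega)e^{-\la\eta',F\ra}\ud\CC\]
is invariant under all $\gamma_\Lambda$. By Lemma \ref{l:tight} it is concentrated on $\Omega_*$, and it is nonzero for some $f$. Together with Lemma \ref{l:unique} this proves Theorem \ref{t:gibbs}.

It also shows that this measure is a multiple of $\nu$ for all admissible $f$ and $F$. We may add any test function to $F$, and Laplace functionals determine finite measures. Hence
\begin{equation}\label{e:factor1}
\CC(\mathrm dx,\mathrm dh,\mathrm d\omega,\mathrm d\eta')=\CC_1(\mathrm dx,\mathrm dh,\mathrm d\eta')\,\nu(\mathrm d\omega)
\end{equation}
for a $\sigma$-finite measure $\CC_1$.

\medskip
\emph{Step 2: The heights.}
Let $H\ge0$ be a continuous, compactly supported function of $(\omega(z))_{|z|\le2}$ with $\nu(H)>0$. For $s>0$ put $\omega^s=\omega-s\one_{z\ne0}$ and
\[H_s(\omega)=\one\Big\{\inf_{z\neq0}\omega(z)\ge s\Big\}H(\omega^s)\,,\qquad\tilde H_s(\omega)=H(\omega)e^{sQ\omega(0)-Q(0,0)s^2/2}\,.\]
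The function $\tilde H_s$ is bounded and continuous. Since $Q\varphi(x)=-Q\omega_x(0)$, the change of variables $\varphi\mapsto\varphi+s\delta_x$ gives
\begin{multline*}
\E\Big[\one\{\omega_x(z)\ge s\ \forall\,0<|z|\le r_N\}f(x/N,h_x-s)H(\omega_x^s)e^{-\la\eta_N^x,F\ra}\Big]\\
=\E\Big[\one\{x\text{ local maximum}\}f(x/N,h_x)\tilde H_s(\omega_x)e^{-\la\eta_N^x,F\ra}\Big]\,.
\end{multline*}
Sum this over $x$, taking $F\ge1$ on a sufficiently large $E_t$.

On $\mathcal G_N(t',R)$ with $t'$ large, the indicator on the left may be replaced by the requirement that $x$ is a local maximum and $\omega_x(z)\ge s$ for $0<|z|\le R$. Moreover $\nu(\omega(z)=s)=0$ by the Gibbs property. Let $N\to\infty$ and then $R\to\infty$. By \eqref{e:campbell} and \eqref{e:factor1},
\[\nu(H_s)\int f(x,h-s)e^{-\la\eta',F\ra}\ud\CC_1=\nu(\tilde H_s)\int f(x,h)e^{-\la\eta',F\ra}\ud\CC_1\,.\]
The right-hand side is positive for some $f$, so $\nu(H_s)>0$. Thus a shift of the height by $s$ multiplies $\CC_1$ by a constant in $(0,\infty)$. This constant is continuous and multiplicative in $s$. Hence, for some $\alpha'\in\R$,
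\begin{equation}\label{e:factor2}
\CC=\CC_0(\mathrm dx,\mathrm d\eta')\,e^{-\alpha'h}\ud h\,\nu(\mathrm d\omega)\,.
\end{equation}
The measure $e^{-\la\eta',F\ra}\CC$ is finite on $E_t$ and nonzero there for large $t$. This forces $\alpha'>0$.

\medskip
\emph{Step 3: The Poisson structure.}
For measurable $u\colon E\to[0,1]$ vanishing outside some $E_t$, let
\[\mathcal L(u)=\E\prod_{\p\in\eta}(1-u(\p))\,,\qquad U(x)=\iint u(x,h,\omega)e^{-\alpha'h}\ud h\,\nu(\mathrm d\omega)\,.\]
We claim that $\mathcal L(u)$ depends only on $U$. For $u_s=(1-s)u_0+su_1$ and $0<s<1$,
\[\frac{\mathrm d}{\mathrm ds}\mathcal L(u_s)=\int(u_0-u_1)(\p)\prod_{\p'\in\eta'}(1-u_s(\p'))\,\CC(\mathrm d\p,\mathrm d\eta')\,.\]
The integral converges absolutely, because $u_0,u_1\le u_s/\min(s,1-s)$ and
\[\sum_\p u_s(\p)\prod_{\p'\ne\p}(1-u_s(\p'))\le1\,.\]
By \eqref{e:factor2} it vanishes if $U_0=U_1$. This proves the claim.

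For large $t$ we may therefore replace $u$ by $\alpha'e^{-\alpha't}U(x)\one_{h>-t}$. This gives
\[\mathcal L(u)=\lim_{t\to\infty}\E e^{-\la Z_t,U\ra}\,,\qquad Z_t=\alpha'e^{-\alpha't}\sum_{(x,h,\omega)\in\eta,\ h>-t}\delta_x\,.\]
Taking $u=\varepsilon\one_{h>0}$ and letting $\varepsilon\to0$ shows that $Z_t$ is tight as $t\to\infty$. Let $Z^\circ$ be a subsequential limit. Then $\mathcal L(u)=\E e^{-\la Z^\circ,U\ra}$ for continuous $u$. So $\eta$ has the law of a Poisson process with random intensity $Z^\circ\otimes e^{-\alpha'h}\ud h\otimes\nu$. By Lemma \ref{l:tight}, $Z^\circ(\partial D)=0$ and $0<Z^\circ(D)<\infty$ almost surely.

The probability that $\eta$ has an atom above a large height $y$ is at least $ce^{-\alpha'y}$. So Theorem \ref{t:drz} gives $\alpha'\ge\alpha$. On the other hand $\eta(E_t)$ grows like $Z^\circ(D)e^{\alpha't}/\alpha'$, so Lemma \ref{l:level} gives $\alpha'\le\alpha$. Hence $\alpha'=\alpha$.

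\medskip
\emph{Step 4: The intensity.}
Fix $\beta>\alpha$, a filter $\kappa$ and $0\le f\in C_c(D)$. Let $X=\kappa*\varphi$, and let $(x_i,h_i,\omega_i)$ be the atoms of $\eta$. We first show that, in law,
\begin{equation}\label{e:partition}
W_N:=\sum_xf(x/N)e^{\beta(X_x-m_N)}\longrightarrow\sum_if(x_i)e^{\beta h_i}Y_\kappa(\omega_i)\,,
\end{equation}
where $Y_\kappa(\omega)=\sum_ze^{-\beta(\kappa*\omega)(z)}$.

Apply Lemma \ref{l:level} with an exponent in $(\alpha,\beta)$. It shows that $W_N$ is tight. It also shows that the points with $X_x<m_N-t_1$ contribute an amount that tends to zero in probability as $t_1\to\infty$, uniformly in large $N$.

The function $2\kappa-\delta_0$ is a filter as well. So with probability close to one, $2X-\varphi\le m_N+t_2$ on the support of $f(\cdot/N)$, for some large $t_2$. Then every point of this support with $X_x\ge m_N-t_1$ lies in $\Gamma_N(2t_1+t_2)$. By \eqref{e:cluster}, $W_N$ is therefore approximated in probability, for large $t$ and $R$ and uniformly in large $N$, by
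\[\sum_{x\text{ local maximum},\ h_x>-t}f(x/N)e^{\beta h_x}\sum_{|z|\le R}e^{-\beta(\kappa*\omega_x)(z)}\,.\]
This is a function of $\eta_N$ that is almost surely continuous at $\eta$. Its limit increases to the right-hand side of \eqref{e:partition} as $t,R\to\infty$. So \eqref{e:partition} holds, and the limit is finite.

By Step 3 and the exponential formula for Poisson processes,
\begin{equation}\label{e:laplace}
\lim_N\E e^{-W_N}=\E\exp\big(-b_\kappa\la Z^\circ,f^{\alpha/\beta}\ra\big)\,,\qquad b_\kappa=\frac{\Gamma(1-\alpha/\beta)}\alpha\,\nu\big(Y_\kappa^{\alpha/\beta}\big)\,.
\end{equation}
Finiteness of the limit in \eqref{e:partition} shows that $b_\kappa<\infty$.

Now let $r$ be large, let $\kappa_r$ be the filter proportional to $\rho(\cdot/r)$, and put $\varepsilon=r/N$. We compare $\Psi_\varepsilon(x)$ with $X'(x)=(\kappa_r*\varphi)(\lfloor Nx\rfloor)$ on the support of $f$. Let $A=\rho*\rho*\log|\cdot|$. By \eqref{e:cov3}, up to errors that are uniformly $o(1)$ as $N\to\infty$,
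\begin{align*}
\Cov(X'(x),X'(y))&=\log N-(\kappa_r*\kappa_r*a)(\lfloor Nx\rfloor-\lfloor Ny\rfloor)+g(x,y)\,,\\
\Cov(\Psi_\varepsilon(x),\Psi_\varepsilon(y))&=\log N-\log r-A(N(x-y)/r)+g(x,y)\,.
\end{align*}
The kernel $\kappa_r*\kappa_r$ has total mass one and is supported in $|v|\le Cr$. There it equals $r^{-4}(\rho*\rho)(v/r)+O(r^{-5})$. Since $a(z)=\log|z|+O(|z|^{-2})$, a Riemann sum approximation gives
\[\sup_{w\in\Z^4}\big|(\kappa_r*\kappa_r*a)(w)-\log r-A(w/r)\big|\to0\qquad(r\to\infty)\,.\]
(For $|w|\ge2Cr$, first subtract $\log|w|$ from both terms.) As $A$ is Lipschitz, the two covariances differ by at most $e_r+o(1)$, where $e_r\to0$ as $r\to\infty$.

For a finite measure $\sigma$, Kahane's Gaussian interpolation gives
\[\Big|\E e^{-\int e^{\beta X'}\mathrm d\sigma}-\E e^{-\int e^{\beta\Psi_\varepsilon}\mathrm d\sigma}\Big|\le\frac{\beta^2}2(e_r+o(1))\sup_{W\ge0}(W^2+W)e^{-W}\le\beta^2e_r+o(1)\,.\]
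Take $\mathrm d\sigma=\varepsilon^{-4}e^{-\beta m_{1/\varepsilon}}f\ud x$. Since $m_N-m_{N/r}\to\alpha\log r$, the difference $\int e^{\beta X'}\mathrm d\sigma-r^{\alpha\beta-4}W_N$ tends to zero in probability. By \eqref{e:laplace} and Theorem \ref{t:bh} there are thus constants $c_r\in(0,\infty)$, independent of $f$, with
\[\Big|\E\exp\big(-c_r\la Z^\circ,f^{\alpha/\beta}\ra\big)-\E\exp\big(-b\la Z,f^{\alpha/\beta}\ra\big)\Big|\le\beta^2e_r\,.\]

Let $c\in[0,\infty]$ be a limit point of $c_r$. The value $c=0$ is impossible because $Z\ne0$. The value $c=\infty$ is impossible because $Z^\circ\ne0$ and $Z$ is locally finite, as one sees by scaling $f$ to zero. So $Z^\circ$ has the law of $c_*Z$ with $c_*=b/c$. In particular $0<Z(D)<\infty$ almost surely.

Along our subsequence we now have
\begin{equation}\label{e:max}
\PP(M_N-m_N\le t)\to\E\exp\Big(-\frac{c_*}\alpha Z(D)e^{-\alpha t}\Big)\,.
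\end{equation}
By \cite[Theorem 1.1]{Sch}, $M_N-m_N$ converges in law along the full sequence. The right-hand side of \eqref{e:max} is strictly decreasing in $c_*$. So $c_*$ depends neither on the subsequence nor on $(r_N)$, and $\eta_N$ converges along the full sequence.

\medskip
\emph{Step 5: Joint convergence.}
Let $f\in C_c^\infty(D)$, and set
\[u_N(x)=\Cov(\varphi_x,\la\Psi_N,f\ra)\,,\qquad u(x)=\lambda^2\int G(x,y)f(y)\ud y\,.\]
By Lemma \ref{l:cov}, $u_N$ is bounded uniformly in $N$, and $u_N-u(\cdot/N)\to0$ uniformly on each $V_N^\delta$. Also $\Var\la\Psi_N,f\ra\to\Var\la\Psi,f\ra$. For a test function $F$ vanishing outside $E_t$, the Cameron--Martin formula gives
\[\E e^{\la\Psi_N,f\ra-\la\eta_N,F\ra}=e^{\frac12\Var\la\Psi_N,f\ra}\,\E e^{-\la\tilde\eta_N,F\ra}\,,\]
where $\tilde\eta_N$ is built from $\varphi+u_N$.

Let $t'=t+\sup_N\|u_N\|_\infty$, and take $\delta,\varepsilon'$ small and $R$ large. With probability close to one, $\mathcal G_N(t'+1,R)$ holds, $\Gamma_N(t')\subset V_N^\delta$, and every local maximum $x\in\Gamma_N(t')$ satisfies $\omega_x(z)\ge\varepsilon'$ for $0<|z|\le r_N$. For $|z|>R$ this last property follows from $\mathcal G_N(t'+1,R)$, and for $|z|\le R$ from $\nu(\omega(z)=0)=0$.

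For large $N$, each such $x$ is then a strict local maximum of $\varphi+u_N$. Conversely, a local maximum of $\varphi+u_N$ with height above $-t$ lies in $\Gamma_N(t')$. By \eqref{e:cluster} it is within distance $R$ of such an $x$, and hence equal to it. It follows that $\la\tilde\eta_N,F\ra$ converges in law to $\sum_iF(x_i,h_i+u(x_i),\omega_i)$. Therefore
\[\E e^{\la\Psi_N,f\ra-\la\eta_N,F\ra}\to e^{\frac12\Var\la\Psi,f\ra}\,\E\exp\Big(-c_*\int(1-e^{-F})e^{\alpha u(x)}Z(\mathrm dx)e^{-\alpha h}\ud h\,\nu(\mathrm d\omega)\Big)\,.\]
Replacing $\Psi$ by $\Psi+u$ replaces $Z$ by $e^{\alpha u}Z$. By the Cameron--Martin formula for $\Psi$, the limit is thus $\E e^{\la\Psi,f\ra-\la\eta,F\ra}$ for the pair $(\Psi,\eta)$ in the theorem. These transforms determine the joint law, and the variables $e^{\la\Psi_N,f\ra}$ are uniformly integrable. This proves the joint convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
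(a) The limit law is given by \eqref{e:max}. Let $\zeta\in C_c^\infty(D)$ take values in $[0,1]$ and equal $1$ on $[\delta,1-\delta]^4$, and put $\zeta_N=\zeta(\cdot/N)$. Then $\sum\zeta_NQ\zeta_N\le C_\delta$. So the laws of $\varphi$ and $\varphi+s\zeta_N$ are within $C_\delta|s|$ in total variation.

For $|s|\le1$ we have $\max(\varphi+s\zeta_N)=M_N+s$, unless $\varphi_x\ge M_N-1$ for some $x\in V_N\setminus V_N^\delta$. By Theorem \ref{t:drz} the probability of this exception tends to zero as $N\to\infty$ and then $\delta\to0$.

Let $U$ be independent and uniform on $[-1,1]$. It follows that the total variation distance between the laws of $M_N$ and $M_N+\varepsilon U$ tends to zero as $N\to\infty$ and then $\varepsilon\to0$. For fixed $\varepsilon$ the densities of $M_N-m_N+\varepsilon U$ converge pointwise, and hence in $L^1$ by Scheff\'e's lemma. The limit law has a density, so (a) follows.

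(b) Let $f\ge0$ be bounded and continuous on $[0,1]^4\times\R$, and zero for $h\le-t$. By \eqref{e:cluster}, on $\mathcal G_N(t,R)\cap\{\Gamma_N(t)\subset V_N^\delta\}$ and for large $N$,
\[\sum_{x\in V_N}f(x/N,h_x)=\sum_{x\text{ local maximum}}\ \sum_{|z|\le R}f\big((x+z)/N,\,h_x-\omega_x(z)\big)\,.\]
Let $N\to\infty$, and then $R\to\infty$ and $\delta\to0$. The limit is finite by Lemma \ref{l:level}.

(c) For $\kappa=\delta_0$, Lemma \ref{l:level} holds on all of $V_N$. So \eqref{e:partition} holds for all nonnegative $f\in C([0,1]^4)$. Put $w_i=e^{\beta h_i}Y_{\delta_0}(\omega_i)$. Given $Z$, the pairs $(x_i,w_i)$ form a Poisson process whose intensity is a constant multiple of $Z(\mathrm dx)\otimes w^{-1-\alpha/\beta}\ud w$. Dividing $\sum_iw_i\delta_{x_i}$ by its total mass gives the claim.
\end{proof}

\end{document}
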